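\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\A}{\mathbf A}\newcommand{\C}{\mathbf C}\newcommand{\Q}{\mathbf Q}
\newcommand{\R}{\mathbf R}\newcommand{\Z}{\mathbf Z}\newcommand{\bK}{\mathbf K}
\newcommand{\E}{\mathcal E}\newcommand{\K}{\mathcal K}\newcommand{\M}{\mathcal M}
\newcommand{\cR}{\mathcal R}\newcommand{\e}{\varepsilon}\newcommand{\bs}{\backslash}
\newcommand{\fin}{\mathrm{fin}}\newcommand{\tH}{\widetilde H}\newcommand{\tP}{\widetilde P}
\DeclareMathOperator{\Sp}{Sp}\DeclareMathOperator{\GSp}{GSp}\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Ht}{Ht}\DeclareMathOperator{\tr}{tr}\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\diag}{diag}\DeclareMathOperator{\re}{Re}
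\newcommand{\mat}[4]{\begin{pmatrix}#1&#2\\#3&#4\end{pmatrix}}

\title{On the Non-vanishing of Standard $L$-functions\\ of Siegel Modular Forms}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
For every $n\ge1$, we show that the standard $L$-function is nonzero at the central point for a positive proportion of Siegel cuspidal eigenforms of degree $n$. This holds for the vector-valued forms of level one and weight at most $X\to\infty$, and for the forms of fixed even weight $k>3n$ on $\Gamma(N)$ as the prime $N\to\infty$. The results are unconditional and involve no harmonic weights. The proof is a lower bound for the rank of the kernel function of the doubling method.

\medskip\noindent 2020 Mathematics Subject Classification: 11F46 (11F66, 11F67, 11F70)

\noindent Keywords and Phrases: Siegel modular forms, central values, doubling method
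\end{abstract}

\tableofcontents

\section{Introduction}

Let $\pi=\otimes_v\pi_v$ be a cuspidal automorphic representation of $G=\Sp(2n)$ over $\Q$. Each unramified component $\pi_p$ has a Satake parameter $t_{\pi_p}\in\mathrm{SO}(2n+1,\C)$, and these are assembled into the standard $L$-function
\[L(s,\pi)=\prod_{p<\infty}L_p(s,\pi),\qquad L_p(s,\pi)=\det(1-t_{\pi_p}p^{-s})^{-1}.\]
At ramified primes we use the local factors of the doubling method, \cite{PSR}, \cite{Y}. The function $L(s,\pi)$ is meromorphic, and it is holomorphic at the central point $s=\frac12$, \cite{Y}. If $\pi$ is generated by a Siegel cusp form $F$, we also write $L(s,F)$.

The distribution of $t_{\pi_p}$ in families is by now well understood for fixed $p$. See Shin and Templier \cite{ST} for general groups. For Siegel modular forms, see Kowalski, Saha and Tsimerman \cite{KST}, Knightly and Li \cite{KL}, and Kim, Wakatsuki and Yamauchi \cite{KWY}. A principal motive for this work is to understand the $L$-functions near $s=\frac12$. In particular, the authors of \cite{KL} ask for an extension of Kitaoka's formula to degree $n$, with moments of $L$-functions in view. The standard $L$-functions form families of symplectic type, so one expects that $L(\frac12,F)\neq0$ for almost all $F$.

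When $n=1$, $L(s,F)$ is a symmetric square. A positive proportion of non-vanishing was obtained by Blomer \cite{Bl} in the level aspect, and by Khan \cite{Kh} for level one and weight up to $X$. Khan's harmonic proportion $19/27$ was recently improved by Balkanova and Frolenkov \cite{BF}. When $n=2$, Blomer and Das \cite{BD} have evaluated a weighted first moment by Kitaoka's formula. It follows that each large even weight contains a form with $L(\frac12,F)\neq 0$. For general $n$, it is shown in \cite{KWY}, under GRH and for regular weights, that the average order of vanishing is bounded as the level grows. As far as we know, a positive proportion has not been obtained for any $n\ge2$. We obtain one for all $n$.

For integers $\lambda_1\ge\dots\ge\lambda_n>n$, let $S_\lambda$ be the space of cusp forms for $\Sp_{2n}(\Z)$ with values in the representation $\sigma_\lambda$ of $\GL_n(\C)$ of highest weight $\lambda$.

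\begin{theorem}\label{weight}
Let $n\ge1$, and let $\mathcal B(X)$ be the union of Hecke eigenbases of the spaces $S_\lambda$ with $\lambda_1\le X$. There is a constant $c_n>0$ such that for all sufficiently large $X$,
\[\#\{F\in\mathcal B(X)\mid L(\tfrac12,F)\neq0\}\ \ge\ c_n\,\#\mathcal B(X).\]
Both sides have order of magnitude $X^{n(n+1)}$.
\end{theorem}

\begin{theorem}\label{level}
Let $n\ge1$ and let $k>3n$ be even. Let $\mathcal B_k(N)$ be an orthogonal basis of the cusp forms of degree $n$ and scalar weight $k$ for the principal congruence subgroup $\Gamma(N)$, each member of which generates an irreducible representation. There is a constant $c_{n,k}>0$ such that for all sufficiently large integers $N$,
\[\#\{F\in\mathcal B_k(N)\mid L(\tfrac12,F)\neq0\}\ \ge\ c_{n,k}\Bigl(\frac{\varphi(N)}N\Bigr)^2\,\#\mathcal B_k(N).\]
\end{theorem}

\noindent{\em Remarks:}

(1) Theorem \ref{level} gives a positive proportion whenever $N$ has boundedly many distinct prime factors. This includes primes, and powers of a fixed prime.

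(2) We have not computed the constants, and the method makes them small. For $n=1$ it does not compete with \cite{Kh} or \cite{BF}.

(3) Theorem \ref{weight} averages over all vector weights. It does not address the much thinner family of scalar-valued forms of level one.

\medskip
The conductors in Theorem \ref{weight} have size $X^{2n}$. A mollified second moment therefore involves Hecke operators of index beyond $X^{2n}$, far outside the range of the known equidistribution theorems. We avoid trace formulas and Kloosterman sums by means of two ideas.

The first is to count non-vanishing values as a rank. The restriction to $G\times G$ of a Siegel Eisenstein series on $\Sp(4n)$ is the kernel of an operator which acts on $\pi$ through a multiple of $L(\frac12,\pi)$. Any operator $\K$ of finite rank satisfies
\begin{equation}\label{rank}
|\tr\K|^2\le\rank(\K)\,\|\K\|^2,
\end{equation}
where $\|\K\|$ is the Hilbert--Schmidt norm. Restricting a kernel to a compact set cannot increase its rank, and neither can composing it with a mollifier. So no integral over $G(\Q)\bs G(\A)$ needs to be regularized, and no harmonic weights appear.

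The second is to produce the whole family from a single Eisenstein series of level one, translated by an element $\tau$ of large height. The trace is then read off high in the cusp. The square of the Hilbert--Schmidt norm is an average over a translated orbit of $G\times G$. This orbit equidistributes with a power saving, which leaves room for a mollifier whose length is a small power of the conductor.

We end by indicating where the ingredients come from. The pullback formula is due to Garrett \cite{Ga}, B\"ocherer \cite{Bo}, and Piatetski-Shapiro and Rallis \cite{PSR}. Twisted pullbacks with level occur in \cite{BS}, and Blomer and Das \cite{BD} mention the formula as an alternative way to study $L(s,F)$. The interpretation of moments as $L^2$-norms of Eisenstein series, and the use of equidistribution to estimate periods, go back to Sarnak \cite{Sa}, Venkatesh \cite{V}, and Michel and Venkatesh \cite{MV}. See Nelson \cite{Ne} for symmetric squares, and \cite{SO} for a recent use of equidistribution to prove non-vanishing for definite orthogonal groups. Section \ref{equi} uses Margulis's thickening argument, as in \cite{EM} and \cite{COU}. The mollifier is of Selberg's type; compare \cite{So}. Projection onto holomorphic forms by an explicit matrix coefficient follows \cite{KL}.

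Implied constants may depend on $n$ and $k$. The letters $A$ and $\delta$ denote positive constants of the same kind, which may change from line to line. We fix $\e=1/(100n)$.

\section{The symplectic group and its double}

\subsection{Definition}
Let $V=\Q^{2n}$ be the standard symplectic space of row vectors, so that $G=\Sp(V)$. Write $[G]=G(\Q)\bs G(\A)$. We give $K_p=G(\Z_p)$ measure $1$, and let $K(N)\subset K_\fin=\prod K_p$ be the principal congruence subgroup. Identify $V_\R$ with $\C^n$ by $(x,y)\mapsto x+iy$, and put $K_\infty=\mathrm U(n)$.

Let $W=V\oplus V$, with the form negated on the second summand, and set
\[H=\Sp(W)\supset G\times G,\qquad \tH=\GSp(W),\qquad m=2n,\qquad\rho=n+\tfrac12 .\]
Note that $\dim G=2n\rho$. Let $\nu$ be the similitude. Let $\bK_\fin=\prod\bK_p\subset\tH(\A_\fin)$ be the stabilizer of $\mathcal L=\Z^{2n}\oplus\Z^{2n}$, with principal congruence subgroups $\bK(q)$. Identify $W_\R$ with $\C^m$ by $(v_1,v_2)\mapsto(v_1,\bar v_2)$, and put $\bK_\infty=\mathrm U(m)$. All functions on $\tH(\A)$ will be invariant under the center. We let $[\tH]$ be the quotient of $\tH(\A)$ by $\tH(\Q)$ and the center. Both $[H]$ and $[\tH]$ have volume $1$.

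The Lagrangians $\Delta=\{(v,v)\}$ and $\Delta'=\{((x,0),(0,y))\}$ are complementary over $\Z$. Let $P=MU\subset H$ and $\tP\subset\tH$ be the stabilizers of $\Delta$, where $M\cong\GL_m$ also preserves $\Delta'$. With $\omega=\bigwedge_i(e_i,e_i)$, define for $h\in\tH(\A)$
\[a(h)=\prod_v|\nu(h_v)|_v^n\frac{\|\omega\|_v}{\|\omega h_v\|_v},\qquad
\|h\|=\prod_v|\nu(h_v)|_v^{-n}\,\|{\textstyle\bigwedge^m}h_v\|_v .\]
Here we use Euclidean norms at infinity, maximum norms at finite places, and the associated operator norms. Then
\begin{equation}\label{dist}
\|x\|=\|x^{-1}\|\ge1,\qquad \|x\|^{-1}\le a(hx)/a(h)\le\|x\|.
\end{equation}
For $g\in G$ put $\|g\|=\|(g,1)\|$. If $g\in G(\Q_p)$, then $a(g,1)=\|g\|^{-1}$.

For $h\in H(\R)$, let $J(h)$ be the determinant of the complex-linear part of $h$. The Cartan decomposition gives $|J(h)|\asymp\|h\|$. For $g\in G(\R)$ put $j(g)=J(g,1)$; then $a(g,1)=|j(g)|^{-1}\le1$. By \cite[Appendix A]{KL}, $j^{-k}$ is the complex conjugate of the lowest weight matrix coefficient of the holomorphic discrete series of weight $k$, and
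\begin{equation}\label{jint}
\int_{G(\R)}|j(g)|^{-\sigma}dg<\infty\qquad(\sigma>2n).
\end{equation}

The orbit of $\Delta$ under $G\times1$ is open and dense in $\tP\bs\tH$ and has trivial stabilizer. It consists of the Lagrangians which meet $V\oplus0$ trivially. Since $a^{2\rho}$ is the modular character of $\tP$, we have the following standard fact.

\begin{lemma}\label{density}
On functions $\Psi\ge0$ on $\tH(\Q_v)$ satisfying $\Psi(bh)=a(b)^{2\rho}\Psi(h)$ for $b\in\tP(\Q_v)$, the functional $\int_{G(\Q_v)}\Psi(g,1)\,dg$ is a constant multiple of $\int_{\bK_v}\Psi$. It is invariant under right translation by $\tH(\Q_v)$.
\end{lemma}

\subsection{Heights}
Consider the numbers $a(\gamma h)$ for $\gamma\in P(\Q)\bs H(\Q)=\tP(\Q)\bs\tH(\Q)$. Let $\Ht(h)=a(\gamma_hh)$ be the largest, and let $u(h)\ge1$ be the ratio of the largest to the second largest. Both are functions on $[\tH]/\bK_\fin$.

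This space is covered by a Siegel set $\mathfrak S\subset H(\R)$. We write its torus variable as $t_1\gg\dots\gg t_m\gg1$, acting by $t_i^{-1}$ on a basis of $\Delta$ and by $t_i$ on the dual basis of $\Delta'$. In classical notation, $a(h)/a(\gamma h)\asymp|\det(CZ+D)|$. On $\mathfrak S$ this is $\gg t_m^{2\rank C}$, and it is $\ll t_m^2$ for the Weyl reflection in the last coordinate. Hence on $\mathfrak S$, and on its bounded right translates,
\begin{equation}\label{siegel}
\Ht\asymp a\asymp t_1\cdots t_m,\qquad u\asymp t_m^2,\qquad\gamma_h=1\ \text{ if $t_m$ is large}.
\end{equation}
Our error terms will be measured by
\[\cR(h)=\Ht(h)^{\rho+\e}u(h)^{-1/10}.\]

\begin{lemma}\label{Rint}
For $Y\ge1$, we have $\int_{\Ht\ge Y}\cR(h)^2dh\ll Y^{-\e}$.
\end{lemma}
\begin{proof}
It is enough to show that $\cR^2\Ht^\e$ is integrable. The Haar measure on $\mathfrak S$ has density $\prod t_i^{-2(m+1-i)}$. In the coordinates $t_j/t_{j+1}$ $(j<m)$ and $t_m$, the exponents of the integrand are $-j(m-j)+3\e j$ and $-\frac25+3\e m$. All of them are negative.
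\end{proof}

\subsection{Adelic Siegel modular forms}
Let $\pi_\lambda$ be the holomorphic discrete series of $G(\R)$ with lowest $K_\infty$-type $\sigma_\lambda$. It is integrable if $\lambda_n>2n$. Let $z_\theta=\exp(i\theta)I_n\in K_\infty$. We say that a vector has {\em energy} $e\in\Z$ if $z_\theta$ acts on it by $\exp(ie\theta)$, and we write $\pi_\lambda[e]$ for the space of such vectors. Put $|\lambda|=\sum\lambda_i$. As a $K_\infty$-module, $\pi_\lambda$ is $\sigma_\lambda\otimes\mathrm{Sym}(\mathrm{Sym}^2\C^n)$, so
\begin{equation}\label{energy}
\sum_e\dim\pi_\lambda[e]\,z^e=\frac{\dim\sigma_\lambda\cdot z^{|\lambda|}}{(1-z^2)^{n(n+1)/2}},\qquad\dim\sigma_\lambda\ll|\lambda|^{n(n-1)/2}.
\end{equation}
Fix an orthogonal decomposition of the cuspidal subspace of $L^2([G])$ into irreducibles $\pi$. By strong approximation, $\dim S_\lambda$ is the number of everywhere unramified $\pi$ with $\pi_\infty=\pi_\lambda$. Likewise $S_k(\Gamma(N))\cong\bigoplus\pi_\fin^{K(N)}$, summed over the $\pi$ with $\pi_\infty=\pi_{(k,\dots,k)}$. We have
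\begin{equation}\label{dims}
\dim S_k(\Gamma(N))\ll N^{2n\rho},\qquad\dim S_\lambda\ll|\lambda|^{n^2}.
\end{equation}
For the first bound, see \cite[\S1]{KWY}. The second follows from Siegel's classical argument, which we recall. Suppose that the Fourier coefficients of $F\in S_\lambda$ vanish at all indices of trace at most $R\in\Z$. The invariant function $\|\sigma_\lambda((\operatorname{Im}Z)^{1/2})F(Z)\|$ attains its maximum $B$ at a point $Z_0$ with $\operatorname{Im}Z_0\ge2\delta I$. Apply the maximum principle to $\exp(-2\pi iRz)F(Z_0+zI)$ on $\operatorname{Im}z\ge-\delta$. This gives $B\le\exp(-2\pi R\delta)2^{|\lambda|/2}B$. So $F$ is determined by $O(|\lambda|^{n(n+1)/2})$ coefficients in $\sigma_\lambda$.

\section{The Siegel Eisenstein series at the central point}

\subsection{Definition}
For $h\in\tH(\R)$, let $\beta(h)$ be the determinant of the vectors $(e_i,e_i)h\in\C^m$, divided by its value at $h=1$. One checks that $\beta(g,1)=j(g)$. Fix an even integer $\ell\ge0$, and set
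\[\Phi_s(h)=a(h)^{\rho+s}\Bigl(\frac{\beta(h_\infty)}{|\beta(h_\infty)|}\Bigr)^{-\ell},\qquad
E(h,s)=\sum_{\gamma\in P(\Q)\bs H(\Q)}\Phi_s(\gamma h).\]
This is the Eisenstein series of degree $m$, weight $\ell$ and level one. It is induced from the trivial representation of $M$, which lies in the discrete spectrum. We use two consequences of Langlands' theory; see \cite[Chapters IV, VI]{MW} and \cite{La}.
\begin{itemize}
\item[(E1)] For some $0<r<\frac14$, $E(h,s)$ is holomorphic and $O(\Ht(h)^A)$ on $|s|\le2r$.
\item[(E2)] Integrating Eisenstein series over $t$ defines a bounded $H(\A)$-equivariant map from $\int^\oplus_\R\mathrm{Ind}_{P(\A)}^{H(\A)}(a^{it})\,dt$ to $L^2([H])$.
\end{itemize}

The standard intertwining operator sends $\Phi_s$ to $c(s)\Phi_{-s}$. Its finite components are given by the Gindikin--Karpelevich formula \cite{KR}. Its real component is given by the identity
\begin{equation}\label{hua}
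\int_{\mathrm{Sym}_m(\R)}\frac{dS}{\det(1+iS)^{s_1}\det(1-iS)^{s_2}}
=\frac{C_m}{2^{m(s_1+s_2)}}\frac{\Gamma_m(s_1+s_2-\rho)}{\Gamma_m(s_1)\Gamma_m(s_2)},
\end{equation}
valid for $\re(s_1+s_2)>m$, where $C_m>0$ and $\Gamma_m(s)=\prod_{j=0}^{m-1}\Gamma(s-\frac j2)$, \cite[\S1]{Sh}. Let
\[b(s)=\zeta(s+\rho)\prod_{j=1}^n\zeta(2s+2j-1),\]
and let $b^*(s)$ be the same product of completed zeta functions. The result is
\[c(s)=4^{ns}\,\frac{b^*(-s)}{b^*(s)}\prod_{j=0}^{m-1}\ \prod_{0\le i<\ell/2}\frac{y_j-1-i}{y_j+i},\qquad y_j=\frac{s+\rho-j}2 .\]
At $s=0$ we have $y_j\notin\Z$ and $1-y_j=y_{m-1-j}$, so the double product equals $(-1)^{m\ell/2}=1$. Since $b^*$ has a simple pole at $0$, it follows that $c(0)=-1$. We put
\begin{equation}\label{Phistar}
\E(h)=\partial_sE(h,s)\big|_{s=0},\qquad
\Phi^*=\partial_s\bigl(\Phi_s+c(s)\Phi_{-s}\bigr)\big|_{s=0}=(2\log a+c'(0))\,\Phi_0 .
\end{equation}

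\subsection{Behavior in the cusp}

\begin{proposition}\label{growth}
The function $\E$ and each of its right Lie derivatives is $O(\Ht^{\rho+\e})$. Moreover, for all $h,x\in\tH(\A)$,
\begin{equation}\label{approx}
\E(hx)=\Phi^*(\gamma_hhx)+O\bigl(\|x\|^{\rho+1/4}\cR(h)\bigr).
\end{equation}
\end{proposition}
\begin{proof}
The series $E(h,s)$ is concentrated on the Borel subgroup, and its constant term along that subgroup has $2^m$ terms, \cite{KR}. Each term is a meromorphic multiple of $\prod t_i^{m+1-i+\chi_i}$, where for some $0\le j\le m$, $\chi$ is a shuffle of
\[(s+1-\rho,\ \dots,\ s+m-j-\rho)\quad\text{and}\quad(-s+1-\rho,\ \dots,\ -s+j-\rho).\]
The terms with $j=0$ and $j=m$ are $\Phi_s$ and $c(s)\Phi_{-s}$. The sum of the others is therefore holomorphic at $0$. Its derivative there is a combination of the same monomials, taken at $s=0$, with coefficients that are polynomials in the $\log t_i$.

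At $s=0$ we have $\chi_i\le i-\rho$ for all $i$, and $\chi_m\le m-1-\rho$ if $0<j<m$. So on $\mathfrak S$ every monomial is $O(a^\rho)$, and those with $0<j<m$ are $O(a^\rho t_m^{-1})$. By \cite[Lemma I.4.1]{MW}, an automorphic form is bounded on a Siegel set by the monomials occurring in its cuspidal components, up to powers of logarithms. Applied to $\E$ and its derivatives, this gives the first assertion.

Let $\E_P$ be the constant term along $U$. The same lemma, applied on $M$, gives $\E_P-\Phi^*\ll a^{\rho+\e}t_m^{-1}$ on $\mathfrak S$. For $h\in\mathfrak S$, $\mathrm{Ad}(h^{-1})$ has norm $O(t_m^{-2})$ on the Lie algebra of $U$. Hence $\E-\E_P\ll a^{\rho+\e}t_m^{-2}$ by the mean value theorem. By \eqref{siegel} we conclude that for all $h$,
\begin{equation}\label{approx0}
\E(h)=\Phi^*(\gamma_hh)+O\bigl(\Ht(h)^{\rho+\e}u(h)^{-1/2}\bigr).
\end{equation}
(When $t_m$ is bounded, this is just the upper bound.)

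If $u(h)>\|x\|^2$, then \eqref{dist} gives $\gamma_{hx}=\gamma_h$ and $u(hx)\ge u(h)/\|x\|^2$, and we apply \eqref{approx0} to $hx$. If $u(h)\le\|x\|^2$, we bound $\E(hx)$ and $\Phi^*(\gamma_hhx)$ separately. In both cases the difference is
\[\ll(\|x\|\Ht(h))^{\rho+\e}\bigl(\|x\|^2/u(h)\bigr)^{1/10},\]
which proves \eqref{approx}.
\end{proof}

\subsection{Approximation by wave packets}

The function $\E$ just fails to be square-integrable. At bounded height it is very close to a function which is.

\begin{lemma}\label{packet}
For $L\ge1$ there is a function $\Upsilon(t)\ll L^2(1+L|t|)^{-10}$ such that
\[\E(h)=\Psi(h)+O\bigl(\exp(-r^2L)\Ht(h)^A\bigr),\qquad\text{where}\quad\Psi(h)=\int_{-r}^r\Upsilon(t)E(h,it)\,dt.\]
\end{lemma}
\begin{proof}
The entire function $\vartheta(z)=\exp(z)\bigl((\exp(z)-1)/z\bigr)^{10}$ satisfies $\vartheta(0)=1$, and $|\vartheta(z)|\le\exp(\re z)$ for $\re z\le0$. By Cauchy's formula,
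\[\E(h)=\frac1{2\pi i}\oint_{|s|=r}\partial_sE(h,s)\exp(Ls^2)\vartheta(Ls)\frac{ds}s .\]
On the left half of the circle, $|\exp(Ls^2)\vartheta(Ls)|\le\exp(-r^2L)$. By (E1) we may discard this half. For the same reason we may replace $\vartheta(Ls)$ by $\vartheta(Ls)-\vartheta(-Ls)$ on the right half. The integrand is now holomorphic at $0$. Move the contour to $[-ir,ir]$ and integrate by parts. The boundary terms are admissible, and we obtain the lemma with
\[\Upsilon(t)=\frac d{dt}\Bigl(\exp(-Lt^2)\,\frac{\vartheta(iLt)-\vartheta(-iLt)}{2\pi t}\Bigr).\qedhere\]
\end{proof}

\section{The test function and its kernel}

\subsection{The two cases}
We prove both theorems together, in terms of a large parameter $X$.

\medskip\noindent{\em Case I (weight aspect).} Take $N=1$ and $\ell=0$. Let $\tau=\tau_X\in P(\R)$ act by $X^{-1/2}$ on $\Delta$ and by $X^{1/2}$ on $\nabla=\{(v,-v)\}$.

\medskip\noindent{\em Case II (level aspect).} Take $X=N$ and $\ell=k$. Let $\tau_0\in\tP(\Q)$ act by $1$ on $\Delta$ and by $N^{-1}$ on $\Delta'$. Let $\tau$ be its image in $\prod_{p|N}\tP(\Q_p)$. Then $\tau\bK_\fin\tau^{-1}$ is the stabilizer of the lattice $\{(v,w)\in\mathcal L\mid v\equiv w\bmod N\}$. It contains $K(N)\times1$ and the diagonal copy of $K_\fin$.

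\medskip
In both cases $a(\tau)=\|\tau\|=X^n$. For $g\in G(\A)$ we write
\[g^\tau=\tau^{-1}(g,1)\tau,\qquad\phi_s(g)=\Phi_s((g,1)\tau)=\prod_v\phi_{v,s}(g_v).\]
We consider continuous functions $f_\infty$ on $G(\R)$ with some or all of the following properties, uniformly in $X$.
\begin{itemize}
\item[(F1)] $\int|f_\infty(g)|\,\|g^\tau\|^{\rho+1/4}dg\ll1$.
\item[(F2)] $\int_\R f_\infty(g_1n_tg_2)\,dt=0$ for all $g_1,g_2$ and every one-parameter group $n_t$ of transvections.
\item[(F3)] The integral $I(s)=\int f_\infty(g)\Phi_s((g^{-1})^\tau)\,dg$ satisfies $|I(0)|\gg1$.
\end{itemize}
Note that (F1) implies $I'(0)\ll1$.

In Case II we take $f_\infty=j^{-k}$. Property (F1) follows from \eqref{jint}, because $k-\rho-\frac14>2n$. Since $n_t-1$ has rank one, $j(g_1n_tg_2)$ is an affine function of $t$. It is unbounded and has no real zero, so (F2) holds (cf.\ \cite[\S5]{KL}). Finally $I(0)=\int|j|^{-k-\rho}>0$. The functions for Case I are constructed in the Appendix.

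\subsection{The mollifier}
For $p\nmid N$ we have $\phi_{p,s}(g)=\|g\|^{-\rho-s}$. By the unramified computation of \cite{Bo} and \cite{PSR}, its Satake transform is
\begin{equation}\label{unram}
\widehat\phi_{p,s}(t)=\det(1-tp^{-1/2-s})^{-1}\,b_p(s)^{-1}
\end{equation}
as a power series in $p^{-s}$, where $b_p$ is the Euler factor of $b$. The set $\{\|g\|=p\}$ is a single double coset. Its measure is $\mu_pp^{2n}$, where $\mu_p=1+p^{-1}+\dots+p^{1-2n}<2$. Let $T_p$ be $p^{-n}$ times its characteristic function. By \eqref{unram}, $\widehat T_p(t)=\tr t-p^{-n}$.

Let $\eta>0$ be a sufficiently small constant, and put
\[Y=X^\eta,\qquad D=X^{\eta^2}.\]
From now on $d$ runs over the squarefree integers $d\le D$ which are prime to $N$. Let $\A^N$ be the adeles away from $N$. Define
\[x_d=\prod_{p|d}\frac{2-\mu_p}{\sqrt p},\qquad
f_d=\prod_{p|d}\Bigl(\frac2{\sqrt p}1_{K_p}-T_p\Bigr)\prod_{p\nmid dN}1_{K_p},\qquad f_\fin=\sum_dx_df_d .\]
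Our test function on $G(\A^N)$ is $f=f_\infty\times f_\fin$. Under (F1),
\begin{equation}\label{fnorm}
\int|f(g)|\,\|g^\tau\|^{\rho+1/4}dg\ll D^A .
\end{equation}

\begin{lemma}\label{moll}
Let $S=\sum_dx_d^2\ge1$.
\begin{enumerate}
\item[(a)] $S\gg\frac{\varphi(N)}N\log D$.
\item[(b)] The function $\Sigma(s)=\int\|g\|^{-\rho-s}f_\fin(g)\,dg$ satisfies $\Sigma(0)=S$ and $\Sigma'(0)\ge0$.
\item[(c)] Let $\re s\ge0$, and let $\psi_s$ be the product of the $\phi_{p,s}$ over $p\le D$, $p\nmid N$. On the corresponding product of local groups,
\[\|\psi_s*f_\fin\|_2^2\ll S\,(1+|s|\log D)^8\,\|\psi_s\|_2^2 .\]
\end{enumerate}
\end{lemma}
\begin{proof}
We have $x_p^2\le p^{-1}$ and $x_p^2=p^{-1}+O(p^{-2})$. Without the condition $(d,N)=1$, the sum $S$ would be $\gg\log D$. Imposing it loses a factor of at most $\prod_{p|N}(1+p^{-1})$. This gives (a). Part (b) is clear from
\[\Sigma(s)=\sum_dx_d\prod_{p|d}p^{-1/2}(2-\mu_pp^{-s}).\]

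For (c), note that $\widehat T_p$ is real and bounded on the tempered spectrum, where \eqref{unram} gives $\widehat\phi_{p,s}=1+p^{-1/2-s}\widehat T_p+O(p^{-1})$. For the Plancherel measure, $\widehat T_p$ has mean $0$ and mean square $\mu_p$. Now pass to the probability measure proportional to $\prod_p|\widehat\phi_{p,s}|^2$ times the Plancherel measure. The functions $Z_p=2p^{-1/2}-\widehat T_p$ become independent random variables. Their means $\alpha_p$ and variances $v_p$ satisfy
\[\alpha_p=p^{-1/2}(2-p^{-s}-p^{-\bar s})+O(p^{-1}),\qquad v_p\le1+O(p^{-1/2}).\]
Extend $Z$, $\alpha$ and $v$ multiplicatively. By the Plancherel theorem, the ratio to be bounded is the mean square of $\sum x_dZ_d$. We expand this sum in the orthogonal functions $\prod_{p|d}(Z_p-\alpha_p)$. The mean square is then
\[\sum_dx_d^2v_d\Bigl|\sum_{d':\,d|d'}x_{d'/d}\,\alpha_{d'/d}\Bigr|^2\le\prod_{p\le D}(1+p^{-1/2}|\alpha_p|)^2\sum_dx_d^2v_d .\]
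The last sum is at most $S\prod_p(1+O(p^{-3/2}))\ll S$. The product is $\ll(1+|s|\log D)^8$, because
\[\sum_{p\le D}\frac{\min(4,2|s|\log p)}p\le4\log(1+|s|\log D)+O(1).\qedhere\]
\end{proof}

\subsection{The kernel function}
For a function $F$ on $\tH(\A)$, put
\[(F\star f)(h)=\int_{G(\A^N)}F\bigl(h\,(g^{-1})^\tau\bigr)f(g)\,dg .\]
The kernel function attached to $f$ is the continuous function on $[G]\times[G]$ given by
\begin{equation}\label{kernel}
\K(x,y)=(\E\star f)((y,x)\tau)=\int_{G(\A^N)}\E((yg^{-1},x)\tau)f(g)\,dg .
\end{equation}
By Proposition \ref{growth} and \eqref{fnorm}, the integral converges absolutely, and
\begin{equation}\label{mainapprox}
(\E\star f)(h)=(\Phi^*\star f)(\gamma_hh)+O(D^A\cR(h)).
\end{equation}

\begin{proposition}\label{spectral}
Suppose that the integral in {\rm(F1)} is finite. Suppose also that, for one fixed $e$, $f_\infty$ is a finite linear combination of functions $\overline{\langle\pi_\lambda(g)v,v'\rangle}$ with $\lambda_n>2n$ and $v,v'\in\pi_\lambda[e]$. Then
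\[\rank\K\le\sum_\pi\dim\pi_\infty[e]\cdot\dim\pi_\fin^{K(N)},\]
where $\pi$ runs over the cuspidal representations for which $\pi_\infty$ is one of these $\pi_\lambda$ and $L(\frac12,\pi)\neq0$.
\end{proposition}
\begin{proof}
Extend $f$ to $G(\A)$ by the normalized characteristic function of $K(N)$ at the primes dividing $N$. This does not change \eqref{kernel}. The function $f_\infty$ is a sum of $K_\infty$-finite coefficients of integrable representations. Its Poincar\'e series therefore converges to the kernel of $R(f)$ and is cuspidal (\cite[\S5]{BB}; see \cite[\S5]{KL} for the adelic argument). Thus
\[\sum_{\gamma\in G(\Q)}f(y'^{-1}\gamma y)=\sum_\pi\sum_{\xi}R(f)\xi(y')\,\overline{\xi(y)} .\]
Here $\pi_\infty$ runs over the given $\pi_\lambda$, and $\xi$ runs over an orthonormal basis of the space $\pi[e]=\pi_\infty[e]\otimes\pi_\fin^{K(N)}$, which $R(f)$ preserves. By Fubini's theorem,
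\[\K(x,y)=\sum_\pi\sum_\xi\overline{\xi(y)}\int_{[G]}\E((y',x)\tau)\,R(f)\xi(y')\,dy' .\]
It remains to show that these integrals vanish when $L(\frac12,\pi)=0$.

For $\xi\in\pi[e]$ and $\re s$ large, the basic identity of the doubling method \cite{PSR} reads
\[\int_{[G]}E((y',x)\tau,s)\,\xi(y')\,dy'=\pi(\phi_s)\xi(x).\]
The function $\phi_s$ is bi-$K(N)$-invariant, and invariant under conjugation by $K_\infty$. So $\pi(\phi_s)=\otimes_v\pi_v(\phi_{v,s})$ is an endomorphism of the finite-dimensional space $\pi[e]$. The factor at infinity is holomorphic for $\re s>-\rho$, since there $\phi_{\infty,s}$ is bounded and $\pi_\infty$ is integrable. For $p|N$, the matrix entries of $\pi_p(\phi_{p,s})$ are doubling zeta integrals of a holomorphic section. These become entire on division by $L_p(s+\frac12,\pi)$, \cite[\S5]{Y}. With \eqref{unram}, we find that
\[\pi(\phi_s)=\frac{L(s+\frac12,\pi)}{b(s)}\,Z_\pi(s),\]
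where $Z_\pi(s)$ is holomorphic at $0$. Now $1/b(s)$ vanishes at $0$. If $L(\frac12,\pi)=0$, then the right side has a double zero, and its derivative at $0$ vanishes.
\end{proof}

\section{The trace and the Hilbert--Schmidt norm}

Fix a compact right $K_\infty$-invariant neighborhood $\Omega_\infty$ of $1$ in $G(\R)$. Let $\Omega$ be the image of $\Omega_\infty K_\fin$ in $[G]$. We regard $\K$ as the kernel of an operator on $L^2(\Omega)$, and write
\[\tr\K=\int_\Omega\K(x,x)\,dx,\qquad\|\K\|^2=\iint_{\Omega\times\Omega}|\K(x,y)|^2dx\,dy .\]

\subsection{The trace}

\begin{proposition}\label{trace}
Under {\rm(F1)} and {\rm(F3)}, we have $|\tr\K|\gg X^{n\rho}S\log X$ for large $X$.
\end{proposition}
\begin{proof}
Let $x\in\Omega_\infty K_\fin$ and $h=(x,x)\tau$. Let $t$ be the torus element with all $t_i=X^{1/2}$. In Case I, $h=\tau(x,x)$, and $\tau$ is the conjugate of $t$ by a fixed element of $U(\R)$. In Case II, $\tau_0^{-1}h$ lies in $t\,(x_\infty,x_\infty)\bK_\fin$ modulo the center. In either case \eqref{siegel} gives $\gamma_h=1$, $\Ht(h)=X^n$ and $u(h)\asymp X$. So the error term in \eqref{mainapprox} is $O(D^AX^{n\rho-1/20})$.

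Because $(x,x)$ acts on $\Delta$ with determinant $1$,
\[(\Phi_s\star f)(h)=X^{n(\rho+s)}I(s)\Sigma(s).\]
By \eqref{Phistar}, the main term is obtained by applying $2\partial_s+c'(0)$ at $s=0$. It is independent of $x$, and equals
\[X^{n\rho}I(0)\bigl(2nS\log X+2\Sigma'(0)+O(S)\bigr).\]
The proposition follows, since $\Sigma'(0)\ge0$.
\end{proof}

\subsection{Equidistribution of the translated orbit}\label{equi}

For a function $F$ on $[\tH]$, set
\[\mathbb TF(h)=\int_{\prod_{p|N}\bK_p}F(hk\tau)\,dk,\qquad F^\flat(h)=\int_{[H]}F(h'h)\,dh'.\]
In Case I, $\mathbb T$ is translation by $\tau$. The value $F^\flat(h)$ depends only on the class of $\nu(h)$ in $\A^*/\Q^*\A^{*2}$. Fix $\xi\ge0$ in $C_c^\infty(G(\R))$ which has integral $1$ and is positive on $\Omega_\infty$, and define
\[\M(F)=\iint_{G(\R)^2}\xi(x)\xi(y)\,\mathbb TF(y,x)\,dx\,dy .\]
Below, $Z$ ranges over the unit ball in the Lie algebra of $H(\R)$.

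\begin{lemma}\label{mixing}
{\rm(a)} If $F\ge0$ is invariant under $K_p\times K_p$ for $p\nmid N$ and under $\bK_p$ for $p|N$, then
\[\iint_{\Omega\times\Omega}F((y,x)\tau)\,dx\,dy\ll\frac N{\varphi(N)}\M(F).\]

{\rm(b)} If $F\ge0$ is $\bK_\fin$-invariant, then $\M(F)\ll\int_{[\tH]}\sup_ZF(h\exp Z)\,dh$.

{\rm(c)} Let $F$ be $\bK(q)$-invariant, where $(q,N)=1$. Suppose that $|F|\le B$ and that $|F(h\exp Z)-F(h)|\le B|Z|^{1/10}$. Then
\[\M(F)=F^\flat(\tau)+O(Bq^AX^{-\delta}).\]
\end{lemma}
\begin{proof}
Part (a) is clear in Case I. In Case II, the cosets $k\tau\bK_\fin$ correspond to the Lagrangian direct summands of $\mathcal L/N\mathcal L$. Their number is
\[N^{2n\rho}\prod_{p|N}\prod_{i=1}^m(1+p^{-i})\ll N^{2n\rho}\frac N{\varphi(N)} .\]
Those with $k\in K_\fin\times K_\fin$ are the graphs of the elements of $G(\Z/N\Z)$, and there are $\gg N^{2n\rho}$ of them. So (a) follows by positivity.

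Let $\epsilon>0$ be small, and let $b\in P(\R)$ be within $\epsilon$ of $1$. Conjugation by $\tau_\infty^{-1}$ fixes a Levi subgroup of $P(\R)$ and does not expand $U(\R)$. Hence $\tau^{-1}b\tau$ is within $O(\epsilon)$ of $1$. For fixed $x$, the map $(y,b)\mapsto(y,x)b$ is a diffeomorphism from $G(\R)\times P(\R)$ onto an open subset of $H(\R)$. Replace $(y,x)$ by $(y,x)b$ in the definition of $\M(F)$, and average over $b$ against a smooth bump function. The integral over $y$ and $b$ becomes $\langle\mathbb TF,\Theta_x\rangle_{[\tH]}$. Here $\Theta_x\ge0$ is a smooth function of integral $1$, supported on the image of $H(\R)\bK(q)$. Its derivatives of any fixed order are $O((q/\epsilon)^A)$.

Taking $q=1$ and $\epsilon$ fixed proves (b), because $\mathbb T$ preserves integrals.

In (c), the averaging costs $O(B\epsilon^{1/10})$. At the same cost we may smooth $F$, so that its derivatives of any fixed order are $O(B\epsilon^{-A})$. We have $\langle\mathbb TF^\flat,\Theta_x\rangle=F^\flat(\tau)$. By strong approximation, the kernel of $F\mapsto F^\flat$ in $L^2([\tH])$ has no nonzero $H(\Q_v)$-fixed vector, for any place $v$. Since $H$ has rank $m\ge2$, Oh's bound \cite[Theorem 1.1]{Oh} applies to this space. It shows that $\bK_v$-finite unit vectors $w_1,w_2$ satisfy
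\[\langle R(\tau_v)w_1,w_2\rangle\ll X_v^{-1/3}\bigl(\dim\langle\bK_vw_1\rangle\dim\langle\bK_vw_2\rangle\bigr)^{1/2}.\]
Here $X_\infty=X$ in Case I, and $X_p$ is the $p$-part of $N$ in Case II. In Case I we sum over $\bK_\infty$-types. In Case II we multiply the norms of the local Hecke operators. In both cases
\[\langle\mathbb T(F-F^\flat),\Theta_x\rangle\ll B(q/\epsilon)^AX^{-1/4}.\]
Now take $\epsilon$ to be a small negative power of $X$.
\end{proof}

\subsection{The Hilbert--Schmidt norm}

\begin{proposition}\label{HS}
Under {\rm(F1)} and {\rm(F2)}, we have $\displaystyle\|\K\|^2\ll\frac N{\varphi(N)}\,S\,(\log X)^3$ for large $X$.
\end{proposition}
\begin{proof}
Write $h=(y,x)\tau$. We split $\Omega\times\Omega$ according to the size of $\Ht(h)$.

\medskip\noindent{\em The range $\Ht(h)\le Y$.} Let $w=\max(0,\min(1,2-\Ht/Y))$ and $F=w\,|\E\star f|^2$. By Lemma \ref{mixing}(a), it suffices to show that $\M(F)\ll S(\log X)^3$.

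Write $\E\star f=\sum_dx_d\E_d$, where $\E_d=\E\star(f_\infty\times f_d)$ is $\bK(d^2)$-invariant. For $h_1\in\tH(\A)$, the operator $\mathrm{Ad}(h_1^{-1})$ has norm $O(\|h_1\|^2)$ on the real Lie algebra. So Proposition \ref{growth} gives
\[\E(h\exp(Z)h_1)-\E(hh_1)\ll(\|h_1\|\Ht(h))^{\rho+\e}\min(1,\|h_1\|^2|Z|)\ll\|h_1\|^{\rho+1/4}\Ht(h)^{\rho+\e}|Z|^{1/10}.\]
By (F1), Lemma \ref{mixing}(c) therefore applies to each $w\,\E_d\overline{\E_{d'}}$, with $q\le D^4$ and $B\ll(DY)^A$. We sum over $d$ and $d'$. The function $F$ is invariant under $(g,g)$ for every $g\in\GSp_{2n}(\widehat\Z)$, so $F^\flat$ is constant. Hence
\begin{equation}\label{low}
\M(F)=\int_{[H]}w\,|\E\star f|^2+O((DY)^AX^{-\delta}).
\end{equation}

Let $\Psi$ be as in Lemma \ref{packet}, with $L$ a large constant multiple of $\log X$. By (E2), $\|\Psi\|_2^2\ll L^3$. For $h_1\in H(\A)$, consider the $L^2$-norm of $w(h)^{1/2}(\E-\Psi)(hh_1)$. It is $O(X^{-1})$ if $\|h_1\|\le X$, and it is always $O((Y\|h_1\|)^{\rho+\e}+L^{3/2})$. By \eqref{fnorm} and Minkowski's inequality,
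\[\|w^{1/2}\cdot((\E-\Psi)\star f)\|_2\ll(DY)^AX^{-1/5}L^{3/2}\ll1 .\]
By Lemma \ref{density}, the norm on $\mathrm{Ind}(a^{it})$ at each place is proportional to the $L^2$-norm of the restriction to $G\times1$. Convolution with $f_\infty$ has norm at most $\|f_\infty\|_1\ll1$. So Lemma \ref{moll}(c) gives $\|\Phi_{it}\star f\|^2\ll S(1+|t|\log D)^8$. By (E2),
\[\|\Psi\star f\|_2^2\ll S\int|\Upsilon(t)|^2(1+|t|\log D)^8dt\ll SL^3 .\]
Together with \eqref{low}, this is the required bound.

\medskip\noindent{\em The range $\Ht(h)>Y$.} Fix $\chi\in C_c^\infty(\R)$ equal to $1$ on $[-1,n+2]$, and put
\[\Phi^\sharp=\Phi^*\cdot\chi(\log a/\log X),\qquad\phi^\sharp(g)=\Phi^\sharp((g,1)\tau).\]
On $\Omega\times\Omega$ we have $\Ht(h)\ll X^n$, and so $u(h)\ll X$ by \eqref{siegel}. If $\|g^\tau\|\le X$, then $\Phi^*$ and $\Phi^\sharp$ agree at $\gamma_hh(g^{-1})^\tau$. By \eqref{fnorm}, the remaining $g$ contribute $\ll D^A\Ht(h)^{\rho+\e}X^{-1/5}\ll D^A\cR(h)$. So \eqref{mainapprox} becomes
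\[(\E\star f)(h)=(\Phi^\sharp\star f)(\gamma_hh)+O(D^A\cR(h)).\]
The functions $\Ht$ and $\cR$ change by bounded factors under bounded right translations. By Lemma \ref{mixing}(a),(b) and Lemma \ref{Rint}, the error term contributes
\[\ll\frac N{\varphi(N)}D^AY^{-\e}\ll\frac N{\varphi(N)}\]
to $\|\K\|^2$.

For the main term, suppose that $\Delta\gamma$ contains a vector $(v,0)\neq0$. The real transvections along this vector fix $\Delta\gamma$ pointwise. So $g\mapsto\Phi^\sharp(\gamma(g,x)\tau)$ is left invariant under them, and (F2) gives $(\Phi^\sharp\star f)(\gamma h)=0$. All other cosets have the form $(\gamma,1)$ with $\gamma\in G(\Q)$. Therefore
\[|(\Phi^\sharp\star f)(\gamma_hh)|^2\le\sum_{\gamma\in G(\Q)}|(\phi^\sharp*f)(x^{-1}\gamma y)|^2,\]
where the convolution is over $G(\A^N)$. The integral of the right side over $y\in[G]$ is $\|\phi^\sharp*f\|^2_{L^2(G(\A))}$.

By \eqref{Phistar} and Fourier inversion in the variable $\log a/\log X$,
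\[\phi^\sharp=\int_\R\widetilde\chi(t)\,\phi_{s(t)}\,dt,\qquad s(t)=\frac{1+it}{\log X},\qquad\widetilde\chi(t)\ll\frac{\log X}{(1+|t|)^{10}} .\]
Put $\sigma=1/\log X$. At the places $v|N\infty$ we use the bound $a((g_v,1)\tau_v)^{2\sigma}\le\|\tau_v\|^{2\sigma}$, and then remove $\tau_v$ by Lemma \ref{density}. With \eqref{jint}, this gives
\[\|\phi_{s(t)}\|_2^2\ll X^{2n\sigma}\prod_{p|N}\int_{G(\Q_p)}\frac{dg}{\|g\|^{2\rho}}\ \prod_{p\nmid N}\int_{G(\Q_p)}\frac{dg}{\|g\|^{2\rho+2\sigma}} .\]
By \eqref{unram} for the trivial representation, $\int\|g\|^{-2\rho-z}dg\le\zeta_p(1+z)\zeta_p(2)^{2n}$ for $z\ge0$. Hence $\|\phi_{s(t)}\|_2^2\ll\frac N{\varphi(N)}\log X$. Finally, Lemma \ref{moll}(c) and Minkowski's inequality give
\[\|\phi^\sharp*f\|_2\ll\Bigl(\frac N{\varphi(N)}S\log X\Bigr)^{1/2}\int_\R|\widetilde\chi(t)|(1+|t|)^4dt\ll\Bigl(\frac N{\varphi(N)}S(\log X)^3\Bigr)^{1/2}.\qedhere\]
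\end{proof}

\section{Proof of the main theorems}

Let $\K$ be the kernel attached to a function $f_\infty$ satisfying (F1) and (F3). Let $\K'$ be attached to one satisfying (F1) and (F2), with the same $\tau$ and $f_\fin$. By Propositions \ref{trace} and \ref{HS} and Lemma \ref{moll}(a),
\begin{equation}\label{ratio}
\frac{|\tr\K|^2}{\|\K'\|^2}\gg\frac{\varphi(N)}N\,\frac S{\log X}\,X^{2n\rho}\gg\Bigl(\frac{\varphi(N)}N\Bigr)^2X^{n(2n+1)}.
\end{equation}

\subsection{Proof of Theorem \ref{level}}
Take $f_\infty=j^{-k}$ and $\K'=\K$. Proposition \ref{spectral} applies with $e=nk$, and the space of this energy in $\pi_{(k,\dots,k)}$ is a line. So $\rank\K$ is at most the number of $F\in\mathcal B_k(N)$ with $L(\frac12,F)\neq0$. The theorem follows from \eqref{rank}, \eqref{ratio} and \eqref{dims}. \qed

\subsection{Proof of Theorem \ref{weight}}
We use the functions $f^{(T)}=C_T\sum_eq_T^eF_e$ of Proposition \ref{arch}. With $\tau=\tau_X$, let $\K$, $\K'$ and $\K_e$ be the kernels attached to $f^{(2X)}$, $f^{(4X)}$ and $C_{4X}q_{4X}^eF_e$, respectively. By \eqref{kernel},
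\[\K_e(x,y)=\frac1{2\pi}\int_0^{2\pi}\K'(x,yz_\theta)\exp(ie\theta)\,d\theta .\]
So the $\K_e$ are bounded on $\Omega\times\Omega$ uniformly in $e$, and $\sum_e\|\K_e\|^2\le\|\K'\|^2$. Comparing Fourier coefficients in $\theta$ gives the uniformly convergent expansion
\[\K=\frac{C_{2X}}{C_{4X}}\sum_e\Bigl(\frac{q_{2X}}{q_{4X}}\Bigr)^e\K_e .\]
We have $C_{2X}\ll C_{4X}$ and $q_{2X}/q_{4X}\le\exp(-1/X)$. Apply \eqref{rank} to each $\K_e$ and use the Cauchy--Schwarz inequality. This gives
\[|\tr\K|^2\ll\|\K'\|^2\sum_e\exp(-2e/X)\rank\K_e .\]
We bound $\rank\K_e$ by Proposition \ref{spectral}. By \eqref{energy},
\[\sum_e\exp(-2e/X)\dim\pi_\lambda[e]\ll X^{n^2}\exp(-|\lambda|/X).\]
Let $r(\lambda)$ be the number of forms in an eigenbasis of $S_\lambda$ with $L(\frac12,F)\neq0$. Then \eqref{ratio} yields
\[\sum_\lambda r(\lambda)\exp(-|\lambda|/X)\gg X^{n(n+1)}.\]
By \eqref{dims}, $\sum_{|\lambda|\le R}\dim S_\lambda\ll R^{n(n+1)}$. So for a large enough constant $C$, the terms with $|\lambda|>CX$ contribute at most half of this lower bound. Hence
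\[\sum_{\lambda_1\le CX}r(\lambda)\gg X^{n(n+1)}\gg\#\mathcal B(CX).\]
Replacing $X$ by $X/C$ completes the proof. \qed

\appendix
\section{Discrete series matrix coefficients for the weight aspect}

Fix $\kappa=4n+4$. For $T\ge2$ and $g\in G(\R)$, define
\[f^{(T)}(g)=T^{2n\rho}J\bigl(\tau_T^{-1}(g,1)\tau_T\bigr)^{-\kappa},\]
and put
\[q_T=\Bigl(\frac{T-1}{T+1}\Bigr)^2,\qquad C_T=T^{2n\rho}\Bigl(\frac{T-T^{-1}}4\Bigr)^{-2n\kappa}.\]

\begin{proposition}\label{arch}
Let $\tau=\tau_X$, with $X$ large.
\begin{enumerate}
\item[(a)] The functions $f^{(2X)}$ and $f^{(4X)}$ satisfy {\rm(F1)} and {\rm(F2)}.
\item[(b)] The function $f^{(2X)}$ satisfies {\rm(F3)}.
\item[(c)] We have $f^{(T)}=C_T\sum_{e\ge n\kappa}q_T^eF_e$. Here $F_e$ is independent of $T$, satisfies $F_e(gz_\theta)=\exp(-ie\theta)F_e(g)$, and satisfies the hypotheses of Proposition \ref{spectral} with energy $e$.
\end{enumerate}
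\end{proposition}
\begin{proof}
(a) We have $a((g,1)\tau)=X^na(g^\tau)\ge X^n\|g^\tau\|^{-1}$. By Lemma \ref{density} and \eqref{jint},
\[X^{2n\rho}\int\|g^\tau\|^{-2\rho}dg\le\int a((g,1)\tau)^{2\rho}dg=\int|j(g)|^{-2\rho}dg\ll1 .\]
For $T=2X$ or $4X$, the element $\tau^{-1}\tau_T$ is fixed, so $|f^{(T)}(g)|\asymp X^{2n\rho}\|g^\tau\|^{-\kappa}$. Since $\kappa\ge3\rho+1$, we obtain
\begin{equation}\label{tight}
\int|f^{(T)}(g)|\,\|g^\tau\|^{\rho+1}dg\ll1,
\end{equation}
which implies (F1). The proof of (F2) is the same as for $j^{-k}$.

(b) Relative to $W=\Delta\oplus\nabla$,
\[\tau_T^{-1}(g,1)\tau_T=\frac12\mat{g+1}{T(g-1)}{T^{-1}(g-1)}{g+1}.\]
By \eqref{tight}, the region $\|g^\tau\|>R$ contributes $O(1/R)$ to $I(0)$. In the remaining region, $g=\exp(Z/X)$ with $Z$ bounded in terms of $R$, and $X^{2n\rho}dg$ tends to a Lebesgue measure in $Z$.

In $W_\R=\C^m$ we have $\nabla=i\Delta$. Use an orthonormal basis of $\Delta$ as complex coordinates. As $X\to\infty$, $g^\tau$ tends to the map $x+iy\mapsto x+i(y+xB)$, where $Z\mapsto B$ is a linear isomorphism onto $\mathrm{Sym}_m(\R)$. With $\tau_{2X}$ in place of $\tau$, the limit is the same map with $2B$ in place of $B$. Its complex-linear part is $1+iB$. Also $a((g^{-1})^\tau)\to|\det(1+iB)|^{-1}$. Thus $I(0)$ tends to a positive multiple of
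\[\int_{\mathrm{Sym}_m(\R)}\det(1+iB)^{-\kappa-\rho/2}\det(1-iB)^{-\rho/2}\,dB .\]
By \eqref{hua} this is nonzero, because $\rho/2\in\frac14+\frac12\Z$ is not a pole of $\Gamma_m$.

(c) Write the action of $g$ on $\C^n$ as $z\mapsto zg_1+\bar zg_2$. Relative to $W=V\oplus V$, we have $\tau_T=\bigl(\begin{smallmatrix}c&-s\\-s&c\end{smallmatrix}\bigr)$, where $c\pm s=T^{\pm1/2}$. So $q_T=s^2/c^2$. Put $g_\C=\bigl(\begin{smallmatrix}g_1&\bar g_2\\g_2&\bar g_1\end{smallmatrix}\bigr)$ and $\gamma_z=\diag(zI_n,z^{-1}I_n)$. The complex-linear part of $\tau_T^{-1}(g,1)\tau_T$ is
\[\mat{c^2g_1-s^2}{-cs\,\bar g_2}{cs\,g_2}{c^2-s^2\bar g_1}=\mat c00s\bigl(g_\C-\gamma_{q_T}\bigr)\mat c00{-s}.\]
Since $(z_\theta)_\C=\gamma_{\exp(i\theta)}$ has determinant $1$, it follows that
\[f^{(T)}(gz_\theta)=C_T\det(g_\C-\gamma_z)^{-\kappa},\qquad z=q_T\exp(-i\theta).\]
This computation is valid for all $T>1$, and $J$ never vanishes. So the rational function $\det(g_\C-\gamma_z)^{-\kappa}$ has no poles in $0<|z|<1$. It vanishes to order $n\kappa$ at $z=0$. Let $F_e(g)$ be its Taylor coefficients. This gives the expansion and the transformation law. Each $F_e$ is an average of right $K_\infty$-translates of a multiple of $f^{(2X)}$, so its integral in (F1) is finite.

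Let $\Pi$ be the holomorphic discrete series of $H(\R)$ of scalar weight $\kappa$, with lowest weight unit vector $v_0$, and put $v=\Pi(\tau_T)v_0$. By \cite[Appendix A]{KL} in degree $2n$,
\[f^{(T)}(g)=T^{2n\rho}\,\overline{\langle\Pi(g,1)v,v\rangle}.\]
By \cite{JV}, the restriction of $\Pi$ to $G(\R)\times G(\R)$ is the direct sum of the $\pi_\lambda\otimes\overline{\pi_\lambda}$ with $\lambda_n\ge\kappa$. The element $(z_\theta,z_\theta)$ commutes with $\tau_T$ and has determinant $1$ in $\bK_\infty$, so it fixes $v$. Hence $v=\sum_ev_e$ with
\[v_e\in\bigoplus_{|\lambda|\le e}\pi_\lambda[e]\otimes\overline{\pi_\lambda[e]}.\]
Therefore $F_e(g)$ is a multiple of $\overline{\langle\Pi(g,1)v_e,v_e\rangle}$, which is a finite sum of the required form.
\end{proof}

\begin{thebibliography}{KWY}
\small
\bibitem[BB]{BB} W. Baily and A. Borel, {\em Compactification of arithmetic quotients of bounded symmetric domains}, Ann. of Math. 84 (1966).
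\bibitem[BF]{BF} O. Balkanova and D. Frolenkov, {\em Non-vanishing of symmetric square $L$-functions in the weight aspect}, arXiv:2609.09942.
\bibitem[Bl]{Bl} V. Blomer, {\em On the central value of symmetric square $L$-functions}, Math. Z. 260 (2008).
\bibitem[BD]{BD} V. Blomer and S. Das, {\em Moments and joint nonvanishing of symplectic $L$-functions}, arXiv:2604.21195.
\bibitem[Bo]{Bo} S. B\"ocherer, {\em \"Uber die Funktionalgleichung automorpher $L$-Funktionen zur Siegelschen Modulgruppe}, J. Reine Angew. Math. 362 (1985).
\bibitem[BS]{BS} S. B\"ocherer and C.-G. Schmidt, {\em $p$-adic measures attached to Siegel modular forms}, Ann. Inst. Fourier 50 (2000).
\bibitem[COU]{COU} L. Clozel, H. Oh and E. Ullmo, {\em Hecke operators and equidistribution of Hecke points}, Invent. Math. 144 (2001).
\bibitem[EM]{EM} A. Eskin and C. McMullen, {\em Mixing, counting, and equidistribution in Lie groups}, Duke Math. J. 71 (1993).
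\bibitem[Ga]{Ga} P. Garrett, {\em Pullbacks of Eisenstein series; applications}, Progr. Math. 46 (1984).
\bibitem[JV]{JV} H. Jakobsen and M. Vergne, {\em Restrictions and expansions of holomorphic representations}, J. Funct. Anal. 34 (1979).
\bibitem[Kh]{Kh} R. Khan, {\em Non-vanishing of the symmetric square $L$-function at the central point}, Proc. London Math. Soc. 100 (2010).
\bibitem[KWY]{KWY} H. Kim, S. Wakatsuki and T. Yamauchi, {\em Equidistribution theorems for holomorphic Siegel cusp forms of general degree: the level aspect}, arXiv:2106.07811.
\bibitem[KL]{KL} A. Knightly and C. Li, {\em On the distribution of Satake parameters for Siegel modular forms}, Doc. Math. 24 (2019).
\bibitem[KST]{KST} E. Kowalski, A. Saha and J. Tsimerman, {\em Local spectral equidistribution for Siegel modular forms and applications}, Compos. Math. 148 (2012).
\bibitem[KR]{KR} S. Kudla and S. Rallis, {\em On the Weil--Siegel formula}, J. Reine Angew. Math. 387 (1988).
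\bibitem[La]{La} E. Lapid, {\em A remark on Eisenstein series}, Progr. Math. 258 (2008).
\bibitem[MV]{MV} P. Michel and A. Venkatesh, {\em The subconvexity problem for $\GL_2$}, Publ. Math. IH\'ES 111 (2010).
\bibitem[MW]{MW} C. M\oe glin and J.-L. Waldspurger, {\em Spectral decomposition and Eisenstein series}, Cambridge Univ. Press, 1995.
\bibitem[Ne]{Ne} P. Nelson, {\em Bounds for twisted symmetric square $L$-functions via half-integral weight periods}, Forum Math. Sigma 8 (2020).
\bibitem[Oh]{Oh} H. Oh, {\em Uniform pointwise bounds for matrix coefficients of unitary representations and applications to Kazhdan constants}, Duke Math. J. 113 (2002).
\bibitem[PSR]{PSR} I. Piatetski-Shapiro and S. Rallis, {\em $L$-functions for the classical groups}, in Lecture Notes in Math. 1254, Springer, 1987.
\bibitem[Sa]{Sa} P. Sarnak, {\em Fourth moments of Gr\"ossencharakteren zeta functions}, Comm. Pure Appl. Math. 38 (1985).
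\bibitem[Sh]{Sh} G. Shimura, {\em Confluent hypergeometric functions on tube domains}, Math. Ann. 260 (1982).
\bibitem[ST]{ST} S. W. Shin and N. Templier, {\em Sato--Tate theorem for families and low-lying zeros of automorphic $L$-functions}, Invent. Math. 203 (2016).
\bibitem[So]{So} K. Soundararajan, {\em Nonvanishing of quadratic Dirichlet $L$-functions at $s=\frac12$}, Ann. of Math. 152 (2000).
\bibitem[V]{V} A. Venkatesh, {\em Sparse equidistribution problems, period bounds and subconvexity}, Ann. of Math. 172 (2010).
\bibitem[Y]{Y} S. Yamana, {\em $L$-functions and theta correspondence for classical groups}, Invent. Math. 196 (2014).
\bibitem[Z]{SO} {\em Nonvanishing of central $L$-values for definite $\mathrm{SO}(n+1)\times\mathrm{SO}(n)$ via equidistribution of stabilizer orbits}, preprint, arXiv:2612.44185.
\end{thebibliography}
\end{document}
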